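\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}

\begin{document}

\title{Regularity of Tempered Relative Bessel Distributions over Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a local field of characteristic zero. Let $H$ be a reductive subgroup, or a Whittaker induction of one, such that a maximal unipotent subgroup acts generically freely on $H\backslash G$. We prove that the relative Bessel distribution of every tempered $H$-equivariant functional is a locally $L^p$ function for some $p>1$. This is the analogue of Harish-Chandra's regularity theorem for the tempered spectrum of relative trace formulae of Jacquet's type, in arbitrary rank. The subgroup need not be symmetric, or even spherical. We also show that the statement for all unitary representations, known for $\mathrm{PGL}_2$, is false for $\SL_2(\BC)\backslash\SL_3(\BC)$.
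\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

For $\mathrm{PGL}_2(\BC)$ and its diagonal torus, relative Bessel functions can be written down. Starting from a complex form of the Weber--Hardy integrals, Chai and Qi \cite{CQ} found that the function attached to the unitary representation $\pi_{\mu,m}$ is a constant multiple of
\begin{equation}\label{eq:CQ}
i\begin{pmatrix}x&1\\1&\end{pmatrix}=e^{2\pi i\Tr(1/2x)}\,|x|^{-1}\boldsymbol J_{\frac12\mu,\frac12m}\Big(\frac1{16x^2}\Big),
\end{equation}
where $\boldsymbol J$ is the Bessel function over $\BC$. This is bounded near $x=0$. With the help of a vanishing theorem of Shalika, they deduced that the relative Bessel distribution is integration against $i$ on the whole group \cite[Propositions 7.1, 7.2]{CQ}. The $p$-adic and real cases are due to Baruch and Mao \cite{BM1,BM2}. It is this regularity theorem that turns an identity of Bessel functions into the identity of distributions required by Jacquet's relative trace formula \cite{J}.

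Relative Bessel distributions occur whenever a period is compared with a Whittaker coefficient, and one would like to know their regularity in general. In higher rank no formula like \eqref{eq:CQ} is available.

Most of the earlier work concerns the group case, that of ordinary Bessel distributions. Baruch proved their smoothness on the open Bruhat cell \cite{Ba1} and their regularity for $p$-adic $\GL_3$ \cite{Ba2}. For split $p$-adic groups see Chai \cite{Ch} and Miao \cite{Mi}. Recently Cai, Chai and Liu \cite{CCL} reduced the split $p$-adic problem to nontrivial bounds for Kloosterman sums and settled types $A$ and $C_2$. Further split groups are treated in \cite{CLYY,CCLY}. In the relative case, Aizenbud and Gourevitch \cite{AG} proved, for spherical subgroups of split real groups, that the distribution is determined by its restriction to the open orbits; see \cite{AGK} for $p$-adic analogues. Their theorem does not bound the function near the boundary.

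In this paper we prove regularity on the tempered spectrum for general $H$, over all local fields of characteristic zero.

\subsection{Main theorem}\label{sec:main}

Let $F$ be such a field and $\psi_F$ a nontrivial unitary character of $F$. Let $\mathbf G$ be a connected quasi-split reductive $F$-group, $\mathbf B=\mathbf{TN}$ a Borel subgroup, and $\psi$ a nondegenerate unitary character of $N$. We write $G=\mathbf G(F)$, $\fg=\operatorname{Lie}G$, and so on. Fix a nondegenerate invariant symmetric form $(\,,)$ on $\fg$.

Let $(E_+,E_0,E_-)$ be an $\mathfrak{sl}_2$-triple in $\fg$, \emph{possibly zero}, such that $\ad E_0$ has even eigenvalues. Let $\mathbf L$ be the centralizer of $E_0$, and let $\mathbf U$ be the unipotent group whose Lie algebra is the sum of the positive eigenspaces. Let $\mathbf H_0$ be a connected reductive subgroup centralizing the triple. We put $\mathbf H=\mathbf H_0\mathbf U$, and take a unitary character $\chi$ of $H$ with
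\[
\chi(\exp Y)=\psi_F((E_-,Y)),\qquad Y\in\fu .
\]
For the zero triple, $\mathbf H$ is any connected reductive subgroup and $\chi$ is any unitary character. Other triples give, for instance, the Whittaker, Shalika, Bessel and Ginzburg--Rallis models. We assume throughout that $N$ acts generically freely on $X=H\backslash G$, that is,
\begin{equation}\label{eq:free}
\fh\cap\Ad(g)\fn=0\quad\text{for some }g\in G.
\end{equation}

Let $(\pi,V)$ be an irreducible smooth admissible representation of $G$, of Casselman--Wallach type if $F$ is Archimedean, with contragredient $\widetilde V$. Take continuous functionals $\ell\in\operatorname{Hom}_H(V,\chi)$ and $\lambda\in\operatorname{Hom}_N(\widetilde V,\psi^{-1})$. For $\Phi\in C_c^\infty(G)$ we have $\ell\circ\pi(\Phi)\in\widetilde V$. The \emph{relative Bessel distribution} is
\[
I(\Phi)=\lambda(\ell\circ\pi(\Phi)).
\]

Put $W_v(g)=\ell(\pi(g)v)$. Fix a norm $\|\cdot\|$ on $G$ as in \S\ref{sec:basic}, and put $\|Hg\|=\inf_{h\in H}\|hg\|$. We say that $\ell$ has \emph{exponent at most $\tau$} if
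\[
\int_X|W_v(x)|^2\|x\|^{-2\tau}dx<\infty\quad\text{for all }v\in V,
\]
and that $\ell$ is \emph{tempered} if this holds for every $\tau>0$. By Bernstein's theorem \cite{Be}, almost every functional in the Plancherel decomposition of $L^2(X)$ is tempered when $X$ has polynomial growth, as real spherical spaces do \cite{KKSS}. In the group case, the invariant pairing of a tempered representation with its contragredient is tempered.

\begin{thm}\label{thm:main}
There exist $\tau>0$ and $p>1$, independent of $\pi$ and $\ell$, with the following property. If $\ell$ has exponent at most $\tau$, in particular if $\ell$ is tempered, then there is a function $i\in L^p_{\mathrm{loc}}(G)$ such that
\[
I(\Phi)=\int_G\Phi(g)\,i(g)\,dg\quad\text{for all }\Phi\in C_c^\infty(G).
\]
\end{thm}

The theorem extends to disconnected $\mathbf H_0$ by passing to the identity component.

In Lemma \ref{lem:free} we construct a Zariski open set $X^\circ=H\backslash G^\circ$ on which $N$ acts freely and properly. For $g\in G^\circ$ we have the orbital integral
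\[
O^{H,N}_\Phi(g)=\int_H\int_N\Phi(hgn)\chi(h)\psi(n)\,dn\,dh .
\]

\begin{cor}\label{cor:orb}
Under the hypotheses of Theorem \ref{thm:main}, for every $\Phi\in C_c^\infty(G)$,
\[
I(\Phi)=\int_{H\backslash G^\circ/N}O^{H,N}_\Phi(g)\,i(g)\,dg,
\]
and the integral converges absolutely. In particular $I(\Phi)$ depends only on these orbital integrals.
\end{cor}

Consequently, an identity between tempered relative Bessel functions gives an identity of distributions for all correspondingly matching test functions, as in \cite[Theorem 8.3]{CQ}.

The theorem of \cite{CQ} covers all generic unitary representations of $\mathrm{PGL}_2(\BC)$. This does not persist in higher rank. Write $|z|_\BC=|z|^2$.

\begin{thm}\label{thm:counter}
Let $G=\SL_3(\BC)$, $H=\SL_2(\BC)$ and $\chi=1$. Let $\pi_a$ be the generic unitary representation induced from $(|\cdot|_\BC^a,1,|\cdot|_\BC^{-a})$, with $\frac16\le a<\frac12$. Then $\pi_a$ has an $H$-invariant functional whose relative Bessel distribution is not a locally integrable function.
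\end{thm}

\subsection{Remarks}

The proof uses no germ expansions and no pointwise bounds for Kloosterman sums. We write $i$ as the Whittaker integral of some $W_v$, and estimate it in mean square on $X^\circ/N$ against a weight that is unbounded at the boundary. Opening the square gives a Whittaker integral of a matrix coefficient of $L^2(X)$, which is tempered by Benoist and Kobayashi \cite{BK}.

Two power savings are then needed. One comes from the oscillation of $\psi$ (Proposition \ref{prop:Xi}). The other comes from the fact that $N$-invariant regular functions are large on most of a distant orbit of a maximal compact subgroup (Lemmas \ref{lem:proper} and \ref{lem:average}).

Regularization by means of the torus, and estimates akin to Proposition \ref{prop:Xi}, appear in Sakellaridis--Venkatesh \cite[\S6.3]{SV} and Beuzart-Plessis \cite{BP}. Propositions \ref{prop:reg} and \ref{prop:lambda} give an Archimedean version of the stable integral of Lapid and Mao \cite{LM}. The lemma behind them is modelled on Kostant's slice theorem \cite{Ko}.

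Some condition on $(H,\chi)$ is necessary. Take $G=\SL_2(F)$, $H=N$ and $\chi=1$, a pair not of the above form. Then $X=F^2\smallsetminus\{0\}$, and the spherical unitary principal series lead to the function $\psi_F(x_2/x_1)|x_1|^{-1+it}$, which is not locally integrable.

For reductive $H$, assumption \eqref{eq:free} holds as soon as one $N$-orbit is relevant. Indeed, if $\psi$ is trivial on $N\cap g^{-1}Hg$, then some element of $(\Ad(g^{-1})\fh)^\perp$ represents $\psi$ on $\fn$. This element is regular by \cite{Ko}, and \cite[Theorem 1.6]{BK} gives \eqref{eq:free}.

We do not determine the best values of $\tau$ and $p$.

\section{Notations and preliminaries}

\subsection{Basic notations}\label{sec:basic}

By restriction of scalars we assume, until \S\ref{sec:counter}, that $F$ is real or $p$-adic. Let $K$ be a maximal compact subgroup of $G$, special if $F$ is $p$-adic. Fix a closed embedding $\mathbf G\subset\SL_e$, and a $K$-invariant norm on $F^e$ that comes from an inner product or a lattice. Let $\|g\|\ge1$ be the operator norm. The function $\|x\|$ on $X$ is proper and $K$-invariant, and $\|xg\|\le\|x\|\|g\|$. Norms on other vector spaces are of the same kind, and are $K$-invariant when $K$ acts.

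Put $\mathbf X=\mathbf H\backslash\mathbf G$. For a finite-dimensional subspace $\CF\subset F[\mathbf X]$, let $|\CF(x)|$ be the norm of evaluation at $x$, and let $G\CF$ be the span of the translates of $\CF$. Let $C^\infty(X,\chi)$ be the space of smooth functions on $G$ with $w(hg)=\chi(h)w(g)$.

Let $y(n)$ be the image of $\log n$ in $\fn/[\fn,\fn]$. We fix a smooth nondecreasing function $\zeta$ on $[0,\infty)$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

\subsection{Decay of matrix coefficients}

Let $\Xi$ be Harish-Chandra's spherical function, and let $\omega(g)$ be the norm of $g$ on $\bigwedge^{\dim N}\fg$. For every $\varepsilon>0$,
\begin{gather}
\omega(g)^{-1/2}\ll\Xi(g)\ll\omega(g)^{-1/2}\|g\|^\varepsilon,\label{eq:HC1}\\
\int_N\Xi(n)\|n\|^{-\varepsilon}dn<\infty.\label{eq:HC2}
\end{gather}
See \cite[\S4.5, Theorem 7.2.1]{Wall} and \cite[\S II.1, Proposition II.4.5]{Wald}.

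\begin{lem}\label{lem:tempered}
For $K$-invariant $\Lambda_1,\Lambda_2\in L^2(X)$ and $n\in N$,
\[
\int_X|\Lambda_1(xn)\Lambda_2(x)|\,dx\ll\Xi(n)\|\Lambda_1\|_2\|\Lambda_2\|_2 .
\]
\end{lem}

\begin{proof}
Let $G^1=\mathbf G_{\mathrm{der}}(F)$. By \cite[Theorem 2]{CHH}, it suffices that $L^2(X)$ be tempered as a representation of $G^1$.

Let $F=\BR$. As a representation of $G^1$, $L^2(X)$ is a direct integral of conjugates of $L^2((H\cap G^1)\backslash G^1)$. By \cite[Theorem 1.6, Corollary 1.3]{BK}, the latter is tempered if the complexified Lie algebra of $H\cap G^1$ meets some maximal unipotent subalgebra trivially. This follows from \eqref{eq:free}. The $p$-adic case is deduced in Appendix \ref{app}.
\end{proof}

\subsection{Regular functions on $X$}

For $x=Hg$, let $d(x)$ be $1$ plus the norm of the linear form
\[
Y\mapsto(E_-,\Ad(g)Y)\quad\text{on }\Ad(g^{-1})\fu .
\]
This is well defined and $K$-invariant. If $H$ is reductive, then $d=1$.

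\begin{lem}\label{lem:proper}
The group $H$ is unimodular and $\mathbf X$ is quasi-affine. There are a finite-dimensional $G$-stable space $\CE\subset F[\mathbf X]$ containing $1$ and a constant $A$ such that
\[
\|x\|\ll\big(|\CE(x)|\,d(x)\big)^A .
\]
\end{lem}

\begin{proof}
Put $\gamma(l)=\det(\Ad(l)|\fu)$ for $l\in\mathbf L$. For $j>0$, the map $(\ad E_-)^j$ is an isomorphism between the eigenspaces of $\ad E_0$ for $j$ and $-j$. Taking determinants shows that $\gamma(l)^2$ is a polynomial in $\Ad(l^{-1})E_-$. Hence $\gamma$ is trivial on $\mathbf H_0$, and $H$ is unimodular. Write $x=Hlk$ with $l\in L$, $k\in K$. Then $d(x)\asymp1+|\Ad(l^{-1})E_-|$, so
\begin{equation}\label{eq:gamma}
|\gamma(l)|\ll d(x)^{O(1)}.
\end{equation}

Since $\mathbf H_0$ is reductive, some representation $V_0$ of $\mathbf L$ contains a vector $v_0$ with closed orbit and stabilizer $\mathbf H_0$. For large $m$, the highest weights of $V_0\otimes\gamma^m$ are dominant for a Borel subgroup of $\mathbf{LU}$. Thus $V_0\otimes\gamma^m=V_1^{\mathbf U}$, where the $\mathbf G$-module $V_1$ is obtained by algebraic induction from the opposite parabolic. Let $v_1\in V_1$ correspond to $v_0$. The pair formed by $v_1$ and a generator of $\bigwedge^{\dim\fu}\fu$ has stabilizer $\mathbf H$. So $\mathbf X$ is quasi-affine.

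Let $\CE$ be spanned by $1$ and the coordinates of $Hg\mapsto g^{-1}v_1$. Then
\[
|l^{-1}v_0|\ll|\gamma(l)|^m|\CE(x)|.
\]
The map $H_0l\mapsto l^{-1}v_0$ is proper. The \L ojasiewicz inequality for real or $p$-adic semialgebraic functions therefore gives
\[
\|x\|\le\inf_{h\in H_0}\|hl\|\ll(1+|l^{-1}v_0|)^{O(1)}.
\]
Now use \eqref{eq:gamma}.
\end{proof}

\begin{lem}\label{lem:free}
There are a nonzero finite-dimensional $T$-stable space $\CF\subset F[\mathbf X]^N$ and $b>0$ with the following property. Put $r(x)=|\CF(x)|$. For every compact $C\subset X$,
\[
\|n\|\ll_C r(x)^{-b}\quad\text{whenever }x,\,xn\in C .
\]
In particular $N$ acts properly and freely on $X^\circ=\{r>0\}$.
\end{lem}

\begin{proof}
By \eqref{eq:free} the generic stabilizer in $\mathbf N$ is trivial. Rosenlicht's cross-section theorem gives a rational map $\nu$ from $\mathbf X$ to $\mathbf N$ with $\nu(xn)=\nu(x)n$. Consider the ideal of those $f\in F[\mathbf X]$ for which the matrix $f\nu$ is regular. It is $N$-stable, and it is nonzero because $\mathbf X$ is quasi-affine. So it contains a nonzero $N$-invariant $f_0$.

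From $n=\nu(x)^{-1}\nu(xn)$ we get $\|n\|\ll_C|f_0(x)|^{-b}$. The same holds for each $T$-translate of $f_0$. Let $\CF$ be the span of these translates.
\end{proof}

The complement of $X^\circ$ has measure zero. We write $d\bar x$ for the quotient measure on $X^\circ/N$. Evaluation at $Hg$ is a translate by $g$ of a fixed nonzero functional on $G\CF$. After enlarging $A$, we may therefore assume that $A\ge1$ and
\begin{equation}\label{eq:lower}
|G\CF(x)|\gg\|x\|^{-A}.
\end{equation}

\begin{lem}\label{lem:average}
Let $\CF'\subset F[\mathbf X]$ be nonzero, finite-dimensional and $B$-stable. For all sufficiently small $c>0$,
\[
\int_K|\CF'(xk)|^{-c}dk\ll|G\CF'(x)|^{-c}.
\]
\end{lem}

\begin{proof}
For $\xi\in(G\CF')^*$ and $g\in G$, let $P_\xi(g)$ be the functional $f\mapsto\xi(f(\cdot\,g))$ on $\CF'$. By homogeneity, it suffices to bound $\int_K|P_\xi(k)|^{-c}dk$ for $\xi$ in a compact set not containing $0$.

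The zero set of $P_\xi$ is right $B$-stable, and $K\times B\to G$ is open. If $P_\xi$ vanished on a nonempty open subset of $K$, it would vanish on $G$, and then $\xi=0$. So Weierstrass preparation applies near each $(\xi_0,k_0)$. In suitable local coordinates on $K$, some component of $P_\xi(k)$ is a unit times a monic polynomial in the first coordinate. If this polynomial has degree $j$ and $cj<1$, the local integral is bounded uniformly in the other variables. We conclude by compactness.
\end{proof}

\section{Regularized Whittaker integrals}

If $F=\BR$, let $\CD$ be the algebra generated by the left and right invariant vector fields on $G$. Let $q(g)\asymp\|g\|^2$ be the square of the Hilbert--Schmidt norm. It is a polynomial, and $|Dq|\ll_D q$ for $D\in\CD$. Put $\rho_R=1-\zeta(q/R)$. For each $D$, the functions $D\rho_R$ are bounded uniformly in $R$.

If $F$ is $p$-adic, let $\rho_R$ run through the characteristic functions of an increasing exhaustion of $N$ by compact open subgroups normalized by $T\cap K$.

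In both cases we define, when the limit exists,
\[
S(m)=\lim_{R\to\infty}\int_N\rho_R(n)m(n)\psi(n)^{-1}dn .
\]

\subsection{Integration by parts along the torus}

Let $M$ be a positive integer and $m\in C^\infty(N)$. If $F=\BR$, let $m^\sharp$ be the sum of the absolute values of the derivatives of $m$ of order at most $2M$, taken along a basis of $\ft$ acting by conjugation. If $F$ is $p$-adic, we assume that $m$ is invariant under conjugation by an open subgroup $T_0$ of $T\cap K$, and put $m^\sharp=|m|$. Implied constants may depend on $T_0$.

\begin{lem}\label{lem:torus}
If the right-hand side below is finite, then $S(m)$ exists and
\[
|S(m)|\ll\int_Nm^\sharp(n)(1+|y(n)|)^{-M}dn .
\]
\end{lem}

\begin{proof}
It suffices to treat compactly supported $m$, and then apply the result to $\rho_Rm$ and $(\rho_R-\rho_{R'})m$. The simple roots are linearly independent, so the orbit map of $T$ through $\psi$ is a submersion into the character group of $N$.

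Let $F$ be $p$-adic. We may replace $\psi^{-1}$ by its average under $T_0$. This average is the Fourier transform of a locally constant compactly supported density. Hence it is bounded and compactly supported in $y(n)$.

Let $F=\BR$. Every linear form $y'$ in $y(n)$ equals $d\psi([Y,\log n])$ for some $Y\in\ft_\BC$. Integration by parts gives $S(y'm)=S(\partial m)$, where $\partial$ is a conjugation vector field plus a constant. These vector fields preserve the polynomials in $y$ of each degree. By induction, $S((1+|y|^2)^Mm)=S(Dm)$ for a polynomial $D$ of degree at most $2M$ in the conjugation vector fields. Now replace $m$ by $(1+|y|^2)^{-M}m$.
\end{proof}

\subsection{Functions of moderate growth}

In this subsection $F=\BR$.

\begin{lem}\label{lem:poly}
For every polynomial $Q$ on $N$ there is $D\in\CD$ such that $S(Qm)=S(Dm)$ for all $m\in C_c^\infty(G)$.
\end{lem}

\begin{proof}
Grade $\fg_\BC=\bigoplus\fg_j$ by the height of roots. Grade the polynomials on $N$ by giving degree $j$ to the coordinates $n\mapsto(Z,\log n)$ with $Z\in\fg_{-j}$. We have $d\psi=(E_\psi,\cdot)$ for a principal nilpotent element $E_\psi\in\fg_{-1}$. By $\mathfrak{sl}_2$-theory, $\ad E_\psi:\fg_{-k}\to\fg_{-k-1}$ is onto for $k\ge0$.

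Let $Y\in\fg_{-k}$ with $k\ge0$. For a homogeneous basis $\{Z\}$ of $\fg_\BC$, write
\[
\Ad(n^{-1})Y=\sum_Zc_Z(n)Z .
\]
If $Z\in\fg_j$, then $c_Z$ has degree $j+k$. Put $p_Y=\sum_{Z\in\fg_1}d\psi(Z)c_Z$. This polynomial has degree $k+1$. It equals $([E_\psi,Y],\log n)$ plus a polynomial in the coordinates of degree at most $k$. Hence the $p_Y$ generate the algebra of polynomials on $N$.

We argue by induction on the degree. It suffices to treat $Q=Q'p_Y$ with $Q'$ homogeneous. Let $L_Y$ and $R_Z$ denote differentiation along $\exp(tY)g$ and $g\exp(tZ)$. On $N$ we have $L_Ym=\sum c_ZR_Zm$. Multiply by $Q'\psi^{-1}$, integrate over $N$, and integrate by parts in the terms with $Z\in\fn_\BC$. This gives
\[
S(Q'p_Ym)=S(Q'L_Ym)-\sum_{Z\notin\fn_\BC}S(Q'c_ZR_Zm)+\sum_{Z\in\fn_\BC}S\big(R_Z(Q'c_Z)\,m\big).
\]
For $Z\in\fg_j$ with $j>0$, the operator $R_Z$ lowers degrees by $j$. So every polynomial on the right has degree at most $\deg Q'+k<\deg Q$, and the induction hypothesis applies.
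\end{proof}

\begin{prop}\label{prop:reg}
For each $a>0$ there is a finite set $\CD_a\subset\CD$ with the following property. Let $m\in C^\infty(G)$ satisfy $|Dm(g)|\ll_D\|g\|^a$ for all $D\in\CD$. Then $S(m)$ exists, and
\[
|S(m)|\ll\sum_{D\in\CD_a}\sup_{g\in G}\|g\|^{-a}|Dm(g)| .
\]
Moreover $S(m(n_0\,\cdot))=\psi(n_0)S(m)$ for $n_0\in N$.
\end{prop}

\begin{proof}
Choose $k$ with $\int_N\|n\|^{a-2k}dn<\infty$. Let $D$ be given by Lemma \ref{lem:poly} for $Q=q^k$. Then
\[
S(\rho_Rm)=\int_ND(q^{-k}\rho_Rm)(n)\,\psi(n)^{-1}dn .
\]
By dominated convergence this tends to $\int_ND(q^{-k}m)\psi^{-1}$, which satisfies the stated bound. The translated cutoffs $\rho_R(n_0^{-1}\,\cdot)$ give the same limit, and the last assertion follows.
\end{proof}

\subsection{Whittaker functionals}

\begin{prop}\label{prop:lambda}
Let $\pi$ and $\lambda$ be as in \S\ref{sec:main}. There is $v\in V$ such that
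\[
\lambda(\widetilde v)=S\big(n\mapsto\langle\pi(n)v,\widetilde v\rangle\big)\quad\text{for all }\widetilde v\in\widetilde V .
\]
\end{prop}

\begin{proof}
We may assume $\lambda\ne0$. For $p$-adic $F$, \cite[Proposition 2.3]{LM} states that this integral stabilizes and defines a nondegenerate pairing between the one-dimensional twisted Jacquet modules of $V$ and $\widetilde V$. The assertion follows.

Let $F=\BR$. By Proposition \ref{prop:reg}, the right-hand side defines a continuous Whittaker functional $\lambda_v$, for any vector $v$ in any Casselman--Wallach representation. By Casselman's subrepresentation theorem, $V$ is a quotient of a smooth principal series $V'$, and $\widetilde V\subset\widetilde V'$. By \cite[\S\S6, 8, 9]{CHM}, the functor of continuous Whittaker functionals is exact, and its value on a principal series is one-dimensional. Hence $\lambda$ extends to $\widetilde V'$, and it suffices to find $v\in V'$ with $\lambda_v\neq0$ on $\widetilde V'$.

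Induce from the Borel subgroup opposite to $B$. Take $v$ and $\widetilde v$ supported in the open cell, so that they are given by functions in $C_c^\infty(N)$. Their matrix coefficient on $N$ is $\int_Nv(n'n)\widetilde v(n')\,dn'$, which has compact support. Thus
\[
\lambda_v(\widetilde v)=\int_Nv\psi^{-1}\cdot\int_N\widetilde v\psi,
\]
and this can be made nonzero.
\end{proof}

\subsection{An integral of $\Xi$}

\begin{prop}\label{prop:Xi}
There are $\varepsilon_0>0$ and an integer $M>0$ such that
\[
\int_N\Xi(n)\|n\|^{\varepsilon_0}(1+|y(n)|)^{-M}dn<\infty .
\]
\end{prop}

\begin{proof}
Let $F=\BR$. For $R\ge1$ put $m_R=(\rho_{2R}-\rho_R)\Xi\ge0$. This function is supported where $\|g\|^2\asymp R$. Each $Dm_R$ is bounded uniformly in $R$, because $\Xi$ is a smooth matrix coefficient of a unitary representation. Let $\mu_R$ be the image of $m_R(n)dn$ under $y$. By \eqref{eq:HC2}, its Fourier transform satisfies
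\begin{equation}\label{eq:trivial}
\widehat\mu_R(\xi)\ll_\varepsilon R^\varepsilon .
\end{equation}

Let $\Delta(\xi)$ be the least norm of the components of $\xi$ along the simple root spaces, and put $Z(\xi)=|\xi|+\Delta(\xi)^{-1}$. If $\Delta(\xi)\ne0$, the character of $N$ given by $\xi$ is $n\mapsto\psi(tnt^{-1})$, where $t$ is a real point of the adjoint torus of norm $\ll Z(\xi)^{O(1)}$. Conjugation by $t$ changes norms, invariant vector fields and the measure $dn$ by factors $Z(\xi)^{O(1)}$. Proposition \ref{prop:reg}, applied with $a=2$ to $m_R(t^{-1}\cdot t)$, therefore gives
\[
\widehat\mu_R(\xi)\ll R^{-1}Z(\xi)^{a'}
\]
for some constant $a'$. A weighted geometric mean of this and \eqref{eq:trivial} gives
\[
\widehat\mu_R(\xi)\ll R^{-\sigma/2}Z(\xi)^{a'\sigma},\qquad0<\sigma<1 .
\]

Choose $\sigma$ with $a'\sigma<1$. Then $Z^{a'\sigma}$ is integrable against a Gaussian. Majorizing the characteristic function of a unit ball by a Gaussian, we find that every unit ball has $\mu_R$-measure $O(R^{-\sigma/2})$. For $M>\dim\fn/[\fn,\fn]$ it follows that
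\[
\int(1+|y|)^{-M}d\mu_R\ll R^{-\sigma/2}.
\]
Summing over $R=2^j$ proves the proposition for any $\varepsilon_0<\sigma$. The $p$-adic case is deduced in Appendix \ref{app}.
\end{proof}

\section{Orbital integrals}\label{sec:orbital}

\subsection{The weights}

Fix $M$ and $\varepsilon_0$ as in Proposition \ref{prop:Xi}. By \eqref{eq:HC1} there is $\theta\in(0,1)$ with $\Xi(n)^{-\theta}\ll\|n\|^{\varepsilon_0}$. Choose $c\in(0,1]$ such that Lemma \ref{lem:average} holds for $\CF$ and for $\CE^N$ with all exponents up to $c$. Put
\[
\kappa=\frac{c\theta}2,\qquad\varepsilon_1=\frac\kappa{2A^2},\qquad\tau=\min\Big(\varepsilon_0,\frac\kappa{4A}\Big).
\]
This is the $\tau$ of Theorem \ref{thm:main}. Define
\[
\beta(x)=r(x)^{-\varepsilon_1}|\CE^N(x)|^{-\kappa},\qquad\varpi(x)=\|x\|^\tau/d(x).
\]
The function $\beta$ on $X^\circ$ is $N$-invariant, and $\varpi$ is $K$-invariant.

By complete reducibility, $G\CE^N=\CE$. The Cauchy--Schwarz inequality, Lemma \ref{lem:average} and \eqref{eq:lower} give
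\begin{equation}\label{eq:weights}
\varpi(x)^{2/\theta}\int_K\beta(xk)^{1/\theta}dk\ll\Big(\|x\|^{2\tau+A\varepsilon_1}d(x)^{-2}|\CE(x)|^{-\kappa}\Big)^{1/\theta}\ll1 .
\end{equation}
The last step is Lemma \ref{lem:proper}, since $2\tau+A\varepsilon_1\le\kappa/A$.

For a smooth function $w$ on $G$ we define $w^\sharp$ as in Lemma \ref{lem:torus}, with right translation by $T$ in place of conjugation. In the $p$-adic case this includes the requirement that $w$ be $T_0$-invariant. We take $T_0$ small enough to preserve the norms on $\CF$ and $\CE^N$. These two spaces are $T$-stable, so
\begin{equation}\label{eq:sharp}
\beta^\sharp\ll\beta,\qquad\zeta(r/\delta)^\sharp\ll1\quad\text{uniformly in }\delta>0 .
\end{equation}

Let $w\in C^\infty(X,\chi)$ and $\varphi\in C_c^\infty(X,\chi^{-1})$, and put
\[
m_{w,\varphi}(n)=\int_Xw(xn)\varphi(x)\,dx .
\]
Then $m_{w,\varphi}(t^{-1}nt)=\int_Xw(xnt)\varphi(xt)\,dx$, and therefore
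\begin{equation}\label{eq:leibniz}
m_{w,\varphi}^\sharp(n)\ll\int_Xw^\sharp(xn)\varphi^\sharp(x)\,dx .
\end{equation}
We say that $w$ is \emph{dominated by} $\Lambda$ if $\Lambda\in L^2(X)$ is $K$-invariant and $w^\sharp\le\Lambda\varpi$.

\subsection{A mean square estimate}

For $w\in C_c^\infty(X,\chi)$ and $x\in X^\circ$ put
\[
O_w(x)=\int_Nw(xn)\psi(n)^{-1}dn .
\]

\begin{prop}\label{prop:meansquare}
If $w\in C_c^\infty(X,\chi)$ is dominated by $\Lambda$, then
\[
\int_{X^\circ/N}|O_w(x)|^2\beta(x)\,d\bar x\ll\|\Lambda\|_2^2 .
\]
The implied constant does not depend on the support of $w$.
\end{prop}

\begin{proof}
Put $\beta_\delta=\beta\,\zeta(r/\delta)$ and $m=m_{w,\,\overline w\beta_\delta}$. By Lemma \ref{lem:free}, $m$ has compact support in $N$. Opening the square gives
\[
\int_{X^\circ/N}|O_w|^2\beta_\delta\,d\bar x=S(m).
\]
By \eqref{eq:sharp}, \eqref{eq:leibniz} and H\"older's inequality,
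\begin{align*}
m^\sharp(n)&\ll\int_X\Lambda(xn)\Lambda(x)\,\varpi(xn)\varpi(x)\beta(x)\,dx\\
&\le\Big(\int_X\Lambda(xn)\Lambda(x)\,dx\Big)^{1-\theta}
\Big(\int_X\Lambda(xn)\Lambda(x)\big(\varpi(xn)\varpi(x)\beta(x)\big)^{1/\theta}dx\Big)^\theta .
\end{align*}
The first integral in the last line is $O(\Xi(n)\|\Lambda\|_2^2)$ by Lemma \ref{lem:tempered}. In the second, write $\beta(x)=\beta(x)^{1/2}\beta(xn)^{1/2}$ and apply the Cauchy--Schwarz inequality. As $\Lambda$ and $\varpi$ are $K$-invariant, this integral is at most
\[
\int_X\Lambda^2\varpi^{2/\theta}\beta^{1/\theta}dx
=\int_X\Lambda(x)^2\varpi(x)^{2/\theta}\int_K\beta(xk)^{1/\theta}dk\,dx\ll\|\Lambda\|_2^2,
\]
by \eqref{eq:weights}. Hence
\[
m^\sharp(n)\ll\Xi(n)^{1-\theta}\|\Lambda\|_2^2\ll\Xi(n)\|n\|^{\varepsilon_0}\|\Lambda\|_2^2 .
\]
Lemma \ref{lem:torus} and Proposition \ref{prop:Xi} give $S(m)\ll\|\Lambda\|_2^2$, uniformly in $\delta$. Let $\delta\to0$ and use monotone convergence.
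\end{proof}

\subsection{Local integrability}

\begin{lem}\label{lem:Lp}
There is $p\in(1,2)$ such that, for every compact $C\subset X$ and every $N$-invariant measurable function $f\ge0$ on $X^\circ$,
\[
\int_Cf^p\,dx\ll_C\Big(\int_{X^\circ/N}f^2\beta\,d\bar x\Big)^{p/2}.
\]
\end{lem}

\begin{proof}
We may assume that $C$ is $K$-stable. Put $\nu_C(x)=\int_N1_C(xn)\,dn$ and $s=2/(2-p)$. By H\"older's inequality,
\[
\int_Cf^pdx=\int_{X^\circ/N}f^p\nu_C\,d\bar x
\le\Big(\int f^2\beta\,d\bar x\Big)^{p/2}\Big(\int\nu_C^s\,\beta^{1-s}d\bar x\Big)^{1/s}.
\]
Where $\nu_C\neq0$ we have $r\ll1$ and $\beta^{-1}\ll r^{\varepsilon_1}$, so $\beta^{1-s}\ll r^{\varepsilon_1}$. Lemma \ref{lem:free} gives $\nu_C\ll r^{-b'}$, with $b'$ independent of $C$. Choose $p>1$ so that $b'(s-2)\le\varepsilon_1/2$. The last integral is then bounded by a multiple of
\[
\int_{X^\circ/N}\nu_C^2\,r^{\varepsilon_1/2}d\bar x=\int_N\int_X1_C(x)1_C(xn)\,r(x)^{\varepsilon_1/2}dx\,dn .
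\]
On the support of the integrand, $r(x)\ll\|n\|^{-1/b}$ by Lemma \ref{lem:free}. By Lemma \ref{lem:tempered}, the double integral is
\[
\ll\int_N\Xi(n)\|n\|^{-\varepsilon_1/2b}dn,
\]
which is finite by \eqref{eq:HC2}.
\end{proof}

In particular, the orbital integral of every test function is locally $L^p$ on $X$.

\section{Regularity of relative Bessel distributions}

Assume that $\ell$ has exponent at most $\tau$. Choose $v$ by Proposition \ref{prop:lambda}, and put $W=W_v$. If $F$ is $p$-adic, take $T_0$ to fix $v$.

\begin{lem}\label{lem:dominated}
The function $W$ is dominated by some $\Lambda$.
\end{lem}

\begin{proof}
For $Y\in\Ad(g^{-1})\fu$ and any $v'\in V$,
\begin{equation}\label{eq:osc}
W_{v'}(g\exp Y)=\psi_F((E_-,\Ad(g)Y))\,W_{v'}(g).
\end{equation}
If $F=\BR$, differentiation gives $d(x)|W_{v'}(x)|\ll|W_{v'}(x)|+\sum_Z|W_{Zv'}(x)|$, where $Z$ runs over a basis of $\fg$. If $F$ is $p$-adic, \eqref{eq:osc} shows that $d$ is bounded on the support of $W_{v'}$. In both cases $|W_{v'}|/\varpi\in L^2(X)$ for every $v'$.

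Put $\Lambda(x)=\varpi(x)^{-1}\sup_{k\in K}W^\sharp(xk)$. If $F=\BR$, the Sobolev inequality on $K$ bounds $\Lambda(x)^2$ by a finite sum of terms $\varpi(x)^{-2}\int_K|W_{v'}(xk)|^2dk$. If $F$ is $p$-adic, the same holds because $v$ has an open stabilizer. Thus $\Lambda\in L^2(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct $i$. Let $\alpha_j$ be the characteristic function of $\{\|x\|\le j\}$. If $F=\BR$, smooth it by right convolution with a fixed function in $C_c^\infty(G)$ of integral one. Put $w_j=\alpha_jW\in C_c^\infty(X,\chi)$. For a suitable constant $a$, the difference $W-w_j$ is dominated by
\[
\Lambda_j=a\Lambda\cdot1_{\{\|x\|\ge j/a\}},\qquad\text{and }\|\Lambda_j\|_2\to0 .
\]
So $w_j-w_{j'}$ is dominated by $\Lambda_j+\Lambda_{j'}$. By Proposition \ref{prop:meansquare}, the functions $O_{w_j}$ converge in mean square, with respect to $\beta\,d\bar x$, to a function $i$ satisfying $i(hgn)=\chi(h)\psi(n)i(g)$. By Lemma \ref{lem:Lp}, $i$ is locally $L^p$ on $X$, hence on $G$, and $O_{w_j}\to i$ in $L^p_{\mathrm{loc}}$.

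Now let $\Phi\in C_c^\infty(G)$, and put $\varphi(g)=\int_H\Phi(hg)\chi(h)\,dh$. Then $\varphi\in C_c^\infty(X,\chi^{-1})$. Let $C$ be a $K$-stable compact set containing its support. If $F$ is $p$-adic, shrink $T_0$ so that it fixes $\varphi$. We have
\[
\langle\pi(n)v,\ell\circ\pi(\Phi)\rangle=\int_G\Phi(g)W(gn)\,dg=m_{W,\varphi}(n).
\]
The choice of $v$ therefore gives $I(\Phi)=S(m_{W,\varphi})$.

Suppose that $w$ is dominated by $\Lambda'$, and that $\varphi'\in C_c^\infty(X,\chi^{-1})$ satisfies $(\varphi')^\sharp\ll1_{C'}$ for some $C'\subset C$. For $x\in C$ we have $\varpi(xn)\ll\|n\|^{\varepsilon_0}$. By Lemma \ref{lem:torus} and \eqref{eq:leibniz},
\begin{equation}\label{eq:bilinear}
|S(m_{w,\varphi'})|\ll\int_N\frac{\|n\|^{\varepsilon_0}}{(1+|y(n)|)^M}\int_{C'}\Lambda'(xn)\,dx\,dn .
\end{equation}
For $C'=C$ the right-hand side is $O(\|\Lambda'\|_2)$, by Lemma \ref{lem:tempered} and Proposition \ref{prop:Xi}.

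Put $\varphi_\delta=\varphi\,\zeta(r/\delta)$. It has compact support in $X^\circ$, so Lemma \ref{lem:free} and Fubini's theorem give $S(m_{w_j,\varphi_\delta})=\int_XO_{w_j}\varphi_\delta$. Let $j\to\infty$ and apply \eqref{eq:bilinear} to $W-w_j$. We obtain
\begin{equation}\label{eq:open}
S(m_{W,\varphi_\delta})=\int_Xi\,\varphi_\delta\,dx .
\end{equation}

It remains to show that the boundary contributes nothing. By \eqref{eq:sharp}, we may apply \eqref{eq:bilinear} to $w=W$ and $\varphi'=\varphi-\varphi_\delta$, with $C'=C\cap\{r\le2\delta\}$ and a constant independent of $\delta$. These sets decrease to a null set. By dominated convergence, $S(m_{W,\varphi-\varphi_\delta})\to0$ as $\delta\to0$. Since $i$ is locally integrable, \eqref{eq:open} yields
\[
I(\Phi)=\int_Xi\,\varphi\,dx=\int_G\Phi(g)\,i(g)\,dg .\qedhere
\]
\end{proof}

Corollary \ref{cor:orb} follows by Fubini's theorem.

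\section{A counterexample over $\BC$}\label{sec:counter}

We prove Theorem \ref{thm:counter}. Realize $X$ as the set of pairs $(v,w)$ of a row and a column vector in $\BC^3$ with $vw=1$. The action is $(v,w)g=(vg,g^{-1}w)$, and it extends to $\GL_3(\BC)$. Take $N$ upper triangular and $\psi(n)=e^{2\pi i\Tr(n_{12}+n_{23})}$. The functions $v_1$ and $w_3$ are $N$-invariant. Put $f=v_1w_3$. On $\{f\ne0\}$, the group $N$ acts simply transitively on the fibres of $(v_1,w_3)$. In particular \eqref{eq:free} holds.

\subsection{The functional}

Let $0<a<\frac12$. The representation $\pi_a$ is irreducible and generic. It is unitary, being induced from a complementary series of $\GL_2(\BC)$.

The map $(v_1,w_3):X\to\BC^2$ is a submersion, and the distribution $|z|_\BC^s$ has poles only at negative integers $s$. Hence
\[
\eta=|v_1|_\BC^{2a-1}\,|w_3|_\BC^{-a-1}
\]
defines, by analytic continuation, a nonzero distribution on $X$. On $G$ it is left $H$-invariant. On the right it transforms under $B$ by
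\[
\delta_B^{-1/2}\cdot(|\cdot|_\BC^{2a},1,|\cdot|_\BC^a).
\]
On $\SL_3$, the exponent $(2a,0,a)$ is a permutation of $(a,0,-a)$. Thus integration against $\eta$ over $G/B$ is a nonzero $H$-invariant functional $\ell$ on $\pi_a$.

Take $\lambda\neq0$. By irreducibility, $I\ne0$. Like $\eta$, the distribution $I$ is multiplied by $|t|_\BC^{3a}$ under $(v,w)\mapsto(tv,t^{-1}w)$. Consequently it is an eigendistribution of the holomorphic and antiholomorphic Casimir operators of $\GL_3(\BC)$.

\subsection{The differential equation}

Suppose that $I$ is a locally integrable function $\xi$ on $X$, and put $z=3a/2$. Equivariance and homogeneity give
\[
\xi(v,w)=e^{2\pi i\Tr(v_2/v_1-w_2/w_3)}\,U(v_1,w_3),\qquad U=|f|_\BC^{-1}|v_1/w_3|_\BC^z\,u(f),
\]
with $u$ a nonzero function on $\BC^\times$.

The holomorphic vector fields of the action are $E_{jk}=v_j\partial_{v_k}-w_k\partial_{w_j}$. We have $E_{12}\xi=E_{23}\xi=2\pi i\xi$ and $E_{13}\xi=0$. Hence
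\[
\sum_{j,k}E_{jk}E_{kj}\,\xi=\Big(\sum_jE_{jj}^2+2(E_{11}-E_{33})+4\pi i(E_{21}+E_{32})\Big)\xi .
\]
Evaluate at $v=(v_1,0,0)$, $w={}^t(v_1^{-1},0,w_3)$. There $E_{21}\xi=2\pi i\xi/f$ and $E_{32}\xi=0$. So the Casimir operator acts on $U$ by
\[
(v_1\partial_{v_1}+1)^2+(w_3\partial_{w_3}+1)^2-2-8\pi^2/f .
\]
It follows that $u$ is an eigenfunction of $(f\partial_f)^2-4\pi^2/f$, and likewise of the conjugate operator. In particular $u$ is real analytic.

In the variable $t$ with $t^2=-16\pi^2/f$, these are Bessel's equations in $t$ and $\bar t$. On the sector $|\arg t|<\pi/4$ we therefore have
\[
u=\sum_{j,k\in\{1,2\}}c_{jk}\,H^{(j)}_\nu(t)\,H^{(k)}_{\nu'}(\bar t)
\]
for some orders $\nu,\nu'$, where the $H^{(j)}$ are Hankel functions and the $c_{jk}$ are not all zero. If $c_{12}$ or $c_{21}$ is nonzero, Hankel's asymptotics show that $u$ grows exponentially on a subsector. Otherwise
\[
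u=|t|^{-1}\big(c_+e^{2i\operatorname{Re}t}+c_-e^{-2i\operatorname{Re}t}+o(1)\big),\qquad(c_+,c_-)\ne(0,0).
\]
In either case, the mean of $|u|$ over $\delta\le|f|_\BC\le2\delta$ is $\gg\delta^{1/4}$ for small $\delta$.

Near the point $v={}^tw=(1,0,0)$, the functions $v_1,v_2,v_3,w_2,f$ are coordinates on $X$, and $|\xi|\asymp|f|_\BC^{-1-z}|u(f)|$. The integral of $|\xi|$ over a neighbourhood of this point is thus
\[
\gg\sum_{j\ge j_0}2^{-j(1/4-z)}.
\]
This diverges when $z\ge\frac14$, that is, when $a\ge\frac16$. The contradiction proves Theorem \ref{thm:counter}.

\appendix

\section{From the complex numbers to $p$-adic fields}\label{app}

Let $F$ be $p$-adic, and fix an abstract embedding $F\hookrightarrow\BC$. We deduce Lemma \ref{lem:tempered} and Proposition \ref{prop:Xi} from their Archimedean cases, by a standard argument with resolution of singularities. For a finite set $P$ of regular functions containing $1$, write $|P|=\max_{f\in P}|f|$, using the normalized absolute value of $F$ or $\BC$.

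\begin{lem}\label{lem:transfer}
Let $\mathbf Y$ be a smooth affine $F$-variety with a nowhere vanishing volume form $\Omega$. Let $P_0,\dots,P_k\subset F[\mathbf Y]$ be as above, and let $s_1,\dots,s_k\in\BR$. If
\[
\int_{|P_0|\le R}|P_1|^{s_1}\cdots|P_k|^{s_k}\,|\Omega|
\]
converges over $\mathbf Y(\BC)$ for every $R$, then it converges over $\mathbf Y(F)$ for every $R$.
\end{lem}

\begin{proof}
Choose a smooth compactification over $F$ whose boundary has strict normal crossings, and on which each $P_j$ defines a morphism to projective space. For a boundary component $D$, let $m_{j,D}$ be the largest order of a pole in $P_j$. Put
\[
e_D=\operatorname{ord}_D\Omega-\sum_{j\ge1}s_jm_{j,D}.
\]
Over either field, the integrand is comparable in local coordinates to $\prod_D|z_D|^{e_D}|dz|$. Convergence over $\BC$ for all $R$ forces $e_D>-1$ whenever $m_{0,D}=0$. Over $F$, the closure of the domain is compact and meets only such components. So the integral converges.
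\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Xi} for $p$-adic $F$]
By \eqref{eq:HC1}, the proposition is equivalent to the convergence of
\[
\int_N\omega(n)^{-1/2}\|n\|^{\varepsilon}(1+|y(n)|)^{-M}dn
\]
for some $\varepsilon>0$ and $M$. Up to bounded factors, this integral has the form in Lemma \ref{lem:transfer}. It converges over $\BC$ by the case already proved, applied to $\mathbf G(\BC)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tempered} for $p$-adic $F$]
Let $G_R=\{\|g\|\le R\}$, and put $\phi(g)=\int_H1_{G_R}(hg)\,dh$. This is a bounded, compactly supported, $K$-invariant function on $X$. Its matrix coefficient is
\[
c_R(g)=\int_X\phi(x)\phi(xg)\,dx=\int_G\int_H1_{G_R}(g')\,1_{G_R}(hg'g)\,dh\,dg' .
\]
Thus
\[
\int_{G^1}c_R(g)^2\|g\|^{-\varepsilon}dg
\]
is an integral of the form in Lemma \ref{lem:transfer}, on $\mathbf G_{\mathrm{der}}\times(\mathbf G\times\mathbf H)^2$. Over $\BC$ we have $c_R\ll\Xi$ on the derived group, by the Archimedean part of the proof. So the integral converges for all $R$ and all $\varepsilon>0$. Hence it converges over $F$.

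Put $K^1=K\cap G^1$. The function $c_R$ is bi-$K$-invariant, and $\operatorname{vol}(K^1gK^1)\gg\|g\|^a$ on $G^1$ for some $a>0$. The convergence just proved gives $c_R(g)\ll\|g\|^{-a/4}$. Using it once more, we find that $c_R\in L^{2+\varepsilon}(G^1)$ for every $\varepsilon>0$.

Every function in $C_c^\infty(X)$ is bounded by a multiple of $\phi$ for some $R$. So a dense subspace of $L^2(X)$ has matrix coefficients in $L^{2+\varepsilon}(G^1)$ for every $\varepsilon>0$. By \cite[Theorem 1]{CHH}, $L^2(X)$ is tempered for $G^1$.
\end{proof}

\end{document}
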